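\documentclass{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
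\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\wf}{WF}
\DeclareMathOperator{\ac}{AC}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\jac}{jac}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\osupp}{\cO\text{-}\supp}

\title[Wave Front Sets of Unitary Representations]{Wave Front Sets of Arbitrary Unitary Representations of Reductive Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a real linear reductive group. Every irreducible unitary representation $\sigma$ of $G$ is induced, first cohomologically and then parabolically, from a representation $\tau$ of the stabilizer of a semisimple element $\lambda\in i\fg^*$, with the infinitesimal character of $\tau$ at bounded distance from $\lambda$. We attach to $\sigma$ the finite union of coadjoint orbits $\cO_\sigma=\Ad^*(G)(\lambda+\wf(\tau))$ and show that $\wf(\pi)=\ac(\bigcup_{\sigma\in\supp\pi}\cO_\sigma)$ for every unitary representation $\pi$ of $G$. This removes the temperedness assumption from the wave front theorem of Harris, He and \'Olafsson. It determines the full asymptotic Plancherel support of every homogeneous space with an invariant density, and gives a criterion for discrete spectrum in an arbitrary unitary representation.
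\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The wave front set of a distribution records the points and codirections in which the distribution fails to be smooth. Howe \cite{howe} made it an invariant of a unitary representation $\pi$ of a Lie group $G$. Collecting the singular codirections of all matrix coefficients at the identity, he obtained a closed $\Ad^*(G)$-invariant cone $\wf(\pi)\subset i\fg^*$.

The orbit method predicts that this cone describes the decomposition of $\pi$ at infinity. Assume that $G$ is of type I and that a finite union of coadjoint orbits $\cO_\sigma$ has been assigned to each $\sigma\in\hat G$. The \emph{orbital support} of $\pi$ and the \emph{asymptotic cone} of a set $S\subset i\fg^*$ are
\[
\osupp\pi:=\bigcup_{\sigma\in\supp\pi}\cO_\sigma,\qquad
\ac(S):=\Big\{\lim_{r\to\infty}\xi_r/t_r:\ \xi_r\in S,\ t_r\to\infty\Big\}\cup\{0\}.
\]
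In the terminology of Budde and Weich \cite{BW}, a \emph{wave front-orbital support theorem} is an identity
\begin{equation}\label{eq:wfos}
\wf(\pi)=\ac(\osupp\pi).
\end{equation}
It holds for abelian and compact groups \cite{howe,KV79} and for simply connected nilpotent groups \cite{BW}. For real reductive groups it was proved by Harris, He and \'Olafsson \cite[Theorem 1.2]{HHO} when $\pi$ is tempered, that is, weakly contained in $L^2(G)$.

The identity is useful because its left side can often be computed when nothing is known about $\supp\pi$. For instance, Harris and Weich \cite[Theorem 2.1]{HW} showed that
\begin{equation}\label{eq:HW}
\wf(L^2(G/H))=\overline{\Ad^*(G)\,i(\fg/\fh)^*}
\end{equation}
whenever $G/H$ has an invariant density. However, $L^2(G/H)$ is frequently not tempered, and several papers have worked towards removing this assumption. Harris \cite{Ha} proved that non-tempered representations contribute no regular semisimple elements to the wave front set. This yields \eqref{eq:wfos} on the regular semisimple set, see \cite[Theorem 1.1]{HW}. Harris and Oshima \cite{HO} treated, at generic points, direct integrals of the representations attached to semisimple orbits in the good range. The general case faces two difficulties. The orbit method does not attach an orbit to every unitary representation, and a non-tempered character is in general not the Fourier transform of a measure.

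In this article we prove \eqref{eq:wfos} for all unitary representations. By a \emph{real reductive group} we mean an open subgroup of the group of real points of a connected reductive algebraic group. Every $\sigma\in\hat G$ can be written as
\[
\sigma\cong\Ind_P^G\big(\cL_\fq(\tau)\big).
\]
Here $\tau$ is an irreducible unitary representation of the stabilizer of a semisimple element $\lambda\in i\fg^*$, its infinitesimal character lies within a fixed distance of $\lambda$, and $\cL_\fq$ is cohomological induction in the good range. We call $(\lambda,\tau)$ an \emph{$R$-datum} of $\sigma$, where $R$ is a large constant independent of $\sigma$ (Definition~\ref{def:datum} and Proposition~\ref{prop:exist}). Following the Jordan decomposition picture of the orbit method \cite{Vo00}, we put
\begin{equation}\label{eq:orbit}
\cO_\sigma:=\Ad^*(G)\big(\lambda+\wf(\tau)\big).
\end{equation}
This is a finite union of coadjoint orbits with the same semisimple part. For tempered $\sigma$ the natural datum gives the closure of the union of orbits used in \cite{HHO}, and for one-dimensional $\tau$ we get a semisimple orbit as in \cite{HO}.

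\begin{theorem}\label{thm:main}
Let $G$ be a real reductive group. Fix a sufficiently large $R$, choose any $R$-datum for each $\sigma\in\hat G$, and define $\cO_\sigma$ by \eqref{eq:orbit}. Then every unitary representation $\pi$ of $G$ satisfies
\[
\wf(\pi)=\ac(\osupp\pi).
\]
\end{theorem}

In particular the right side does not depend on the choices. No classification of $\hat G$ is needed, and complementary series are included. Non-reductive groups and non-linear covers are not treated here. From \eqref{eq:HW} and \cite[Proposition 1.5]{howe} we obtain at once:

\begin{corollary}\label{cor:main}
Let $G$ be a real reductive group.
\begin{enumerate}[(i)]
\item If $H\subset G$ is closed and $G/H$ has a nonzero invariant density, then
\[
\ac\big(\osupp L^2(G/H)\big)=\overline{\Ad^*(G)\,i(\fg/\fh)^*}.
\]
\item If $G$ is a closed subgroup of a Lie group $G'$ and $\Pi$ is a unitary representation of $G'$, then $\ac(\osupp\Pi|_G)$ contains the projection of $\wf(\Pi)$ to $i\fg^*$.
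\end{enumerate}
\end{corollary}

Part (i) was known for tempered spaces and on the regular semisimple set \cite[Theorems 1.1 and 1.2]{HW}, and on an open dense part of the right side when $\fh$ is algebraic \cite[Theorem 1.4]{HO}. Since Theorem~\ref{thm:main} also controls nilpotent parts, it can detect discrete spectrum at singular points.

\begin{theorem}\label{thm:discrete}
Let $\pi$ be a unitary representation of a real reductive group, and let $\xi\in\wf(\pi)$ be a nonzero elliptic element whose stabilizer $L$ has compact center. Assume that $\xi+e\notin\wf(\pi)$ for all nonzero nilpotent $e\in i\fl^*$. Then $\pi$ has infinitely many inequivalent irreducible subrepresentations which are cohomologically induced in the good range from finite-dimensional unitary representations.
\end{theorem}

The closest earlier result is \cite[Theorem 1.7]{HO}. It needs no condition on the center, but it is specific to $L^2(G/H)$.

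For a single irreducible representation, Theorem~\ref{thm:main} describes the wave front set of an induced representation, a question that goes back to \cite{BV}. The new point is uniformity over the unitary dual. We expand the character of $\sigma$ in a Taylor series in the bounded part of its infinitesimal character. This is a relative version of the expansion of Barbasch and Vogan \cite{BV}. By Harish-Chandra's method of descent, the Fourier transform of every term lives on $\cO_\sigma$, which gives $\wf\subset\ac$. By the theorem of Schmid and Vilonen \cite{SV}, the first term is a positive measure. This does not yet give the other inclusion, because the measure can degenerate when $\lambda/\|\lambda\|$ approaches a wall. We use Zuckerman's translation argument \cite{Zu} to show that, away from $\wf(\pi)$, the measure would have to vanish to \emph{infinite} order at the limiting parameter. Semialgebraic geometry shows that it vanishes only to finite order.

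\section{Preliminaries}

\subsection{Wave Front Sets}

In this subsection $G$ is a unimodular Lie group of dimension $n$, with a Euclidean norm on $\fg$. Hilbert spaces are separable. For a Schwartz function $f$ on $i\fg^*$ and a tempered distribution $T$ on $\fg$ we put
\[
\check f(X):=\int_{i\fg^*}f(\eta)e^{-\eta(X)}\,d\eta,\qquad \widehat T(f):=T(\check f),
\]
with $d\eta$ normalized so that $\widehat{e^\xi}=\delta_\xi$. For a unitary representation $\pi$ and $\phi\in C_c^\infty(\fg)$ let $\pi(\phi):=\int_\fg\phi(X)\pi(\exp X)\,dX$. By convention $0\in\wf(\pi)$. The nonzero points are characterized as follows.

\begin{lemma}[{\cite[Theorem 1.4]{howe}, \cite[Lemma 2.5]{HHO}}]\label{lem:howe}
A nonzero $\xi\in i\fg^*$ lies outside $\wf(\pi)$ if and only if there are neighborhoods $V$ of $0\in\fg$ and $U$ of $\xi$ such that, for every $\chi\in C_c^\infty(V)$, we have $\|\pi(\chi e^{-t\eta})\|=O(t^{-\infty})$ as $t\to\infty$, uniformly in $\eta\in U$.
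\end{lemma}

Hence $\wf$ is monotone under weak containment and takes finite direct sums to unions. We need a version of the lemma with test functions that concentrate at the origin, in the spirit of \cite[Chapter 3]{Fo}.

\begin{definition}
For $a\in C_c^\infty(\fg)$, $t\geq1$ and $\eta\in i\fg^*$ define the \emph{wave packet}
\[
a_{t,\eta}(X):=a(\sqrt t\,X)e^{-t\eta(X)}.
\]
A quantity depending on $a,t,\eta$ is \emph{negligible} on a bounded open set $U\subset i\fg^*$ if it is $O(t^{-\infty})$, uniformly for $\eta\in U$ and for $a$ in any bounded subset of $C_c^\infty(\fg)$.
\end{definition}

If $Q$ is a differential operator of order $m$ with smooth coefficients, then
\begin{equation}\label{eq:diffop}
Qa_{t,\eta}=t^m\,b_{t,\eta},
\end{equation}
where $b$ depends on $a,t,\eta$ but stays in a bounded set as long as $a$ and $\eta$ do.

\begin{lemma}\label{lem:packet}
A nonzero $\xi$ lies outside $\wf(\pi)$ if and only if $\|\pi(a_{t,\eta})\|$ is negligible near $\xi$.
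\end{lemma}

\begin{proof}
Let $\xi\notin\wf(\pi)$, and take $\chi$ as in Lemma~\ref{lem:howe} with $\chi=1$ near $0$. Write $a=\check f$. For large $t$,
\[
\pi(a_{t,\eta})=\int f(\zeta)\,\pi\big(\chi e^{-t(\eta+\zeta/\sqrt t)}\big)\,d\zeta .
\]
For small $\varepsilon$, the region $\|\zeta\|\leq\varepsilon\sqrt t$ contributes $O(t^{-\infty})$ by Lemma~\ref{lem:howe}. So does its complement, because $f$ decays rapidly.

Conversely, let $\|\pi(a_{t,\eta})\|$ be negligible on $U\ni\xi$. Put $\psi(g)=\chi(\log g)e^{-t\eta(\log g)}$ and fix $\kappa\in C_c^\infty(\fg)$ of integral one. Invariance of Haar measure gives
\[
\int_G\psi(g)\pi(g)\,dg=t^{n/2}\int_G\pi(g)\int_\fg\kappa(\sqrt t\,Y)\psi(g\exp Y)\pi(\exp Y)\,dY\,dg .
\]
Write $\eta(\log(g\exp Y))=\eta(\log g)+\eta_g(Y)+r(Y)$, with $\eta_g$ linear and $r(Y)=O(\|Y\|^2)$. All derivatives of $Y\mapsto t\,r(Y/\sqrt t)$ are bounded on $\supp\kappa$. So the inner integral is $\pi(b_{t,\eta_g})$ with $b$ in a bounded set. If $\supp\chi$ is small and $\eta$ is close to $\xi$, then $\eta_g\in U$ for all $g$ that contribute. The Haar density can be absorbed into $\chi$, and Lemma~\ref{lem:howe} gives $\xi\notin\wf(\pi)$.
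\end{proof}

Fix $a^0\in C_c^\infty(\fg)$ equal to one near $0$. For $f\in C_c^\infty(i\fg^*)$ we will use the superposition of wave packets
\begin{equation}\label{eq:ft}
f_t(X):=a^0(\sqrt t\,X)\check f(tX)=\int f(\eta)\,a^0_{t,\eta}(X)\,d\eta .
\end{equation}

\subsection{Reductive Lie Groups}

From now on $G$ is a real reductive group. We realize it as a matrix group stable under transposition, with Cartan involution $\theta$, maximal compact subgroup $K$ and Cartan decomposition $\fg=\fk\oplus\fs$. The trace form induces a bilinear form $\langle\cdot,\cdot\rangle$ on $\fg_\CC^*$. Together with division by $i$ it identifies $i\fg^*$ with $\fg$. In this way we speak of Jordan decompositions and eigenvalues in $i\fg^*$, and we regard $\fl^*\subset\fg^*$ for $\theta$-stable subalgebras $\fl$. Norms are Hilbert--Schmidt norms. We write $g\cdot\xi$ for the coadjoint action, $G_\xi$ for the stabilizer, and $\beta_\cO$ for the Liouville measure of an orbit $\cO$.

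For an admissible representation $\sigma$ of finite length, its character on the Lie algebra is $\Theta_\sigma(\phi):=\tr\sigma(\jac^{1/2}\phi)$. Here $\jac$ is the Jacobian of $\exp$, and $\phi$ is supported in a fixed small neighborhood of $0$. The next lemma is a uniform version of Howe's comparison between the wave front sets of a representation and of its character.

\begin{lemma}\label{lem:trace}
Let $\pi$ be a direct sum of irreducible unitary representations $\sigma$. A nonzero $\xi$ lies outside $\wf(\pi)$ if and only if $\sup_\sigma|\Theta_\sigma(a_{t,\eta})|$ is negligible near $\xi$.
\end{lemma}

\begin{proof}
By \eqref{eq:diffop} we may ignore the factor $\jac^{1/2}$. Let $\Omega=1-\sum X_j^2$ for an orthonormal basis $X_j$ of $\fk$. A $K$-type $\delta$ occurs in $\sigma$ at most $C\dim\delta$ times. So for large $m$ the trace norm of $\sigma(\Omega)^{-m}$ is bounded independently of $\sigma$. Integration by parts and \eqref{eq:diffop} give
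\[
|\tr\sigma(a_{t,\eta})|\leq C\|\sigma(a_{t,\eta})\sigma(\Omega)^m\|\leq Ct^{2m}\|\pi(b_{t,\eta})\|,
\]
and one implication follows from Lemma~\ref{lem:packet}.

For the other, substitute $\exp(-X)\exp(Y)=\exp(Z)$ in the double integral for $\sigma(a_{t,\eta})^*\sigma(a_{t,\eta})$. Then $Y=X+Z+r(X,Z)$, where $r$ vanishes to second order at the origin, and the oscillating factor is $e^{-t\eta(Z)}e^{-t\eta(r(X,Z))}$. The second factor has bounded derivatives in the variables $\sqrt t\,X$ and $\sqrt t\,Z$. Integrating over $X$ we find
\[
\sigma(a_{t,\eta})^*\sigma(a_{t,\eta})=t^{-n/2}\sigma(b_{t,\eta}),
\]
with $b$ in a bounded set and independent of $\sigma$. Therefore $\|\sigma(a_{t,\eta})\|^2\leq\tr\sigma(b_{t,\eta})$, and Lemma~\ref{lem:packet} applies.
\end{proof}

We now state the results from representation theory on which the proof rests. Let $D$ be the discriminant of $\fg$, the invariant polynomial which restricts to the product of all roots on a Cartan subalgebra, and let $2d$ be its degree. By a theorem of Harish-Chandra, $|D|^{-1/2}$ is locally integrable. For a $\theta$-stable Cartan subalgebra $\fh=\ft\oplus\fa$ and a positive system $\Psi$ of imaginary roots put
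\[
C_\Psi:=\{x\in i\fh^*:\langle x,\alpha\rangle\geq0\text{ for all }\alpha\in\Psi\}.
\]

\begin{theorem}[Harish-Chandra, see {\cite[Part I]{Va}} and \cite{Ro78,Ro80}]\label{thm:orbitFT}
There are $G$-invariant locally integrable functions $F(\nu)=F_{\fh,\Psi}(\nu)$ on $\fg$, for $\nu\in\fh_\CC^*$, with the following properties.
\begin{enumerate}[(i)]
\item If $x\in C_\Psi$ is regular, then $\widehat{F(x)}=\beta_{G\cdot x}$.
\item On each component of the regular set of a Cartan subalgebra $\fh'$,
\[
F(\nu)(X)=|D(X)|^{-1/2}\sum_w a_w\,e^{\nu(wX)}.
\]
Here $w$ runs over the isomorphisms $\fh'_\CC\to\fh_\CC$ induced by inner automorphisms of $\fg_\CC$. The $a_w$ do not depend on $\nu$, and $a_w\neq0$ implies $\re x(wX)\leq0$ for $x\in C_\Psi$ and $X$ in the component.
\end{enumerate}
\end{theorem}

Let $\Box$ be the constant coefficient operator with $\Box e^\xi=\langle\xi,\xi\rangle e^\xi$. By (i) and analytic continuation in $\nu$ we have, as distributions,
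\begin{equation}\label{eq:box}
\Box F(\nu)=\langle\nu,\nu\rangle F(\nu).
\end{equation}
We write $\partial_y$ for the derivative with respect to the parameter $\nu$ in the direction $y\in\fh_\CC^*$.

\begin{lemma}\label{lem:taylor}
The following statements hold uniformly in $x\in C_\Psi$.
\begin{enumerate}[(i)]
\item We have $|\partial_y^kF(x)(X)|\leq C_k(\|y\|\|X\|)^k|D(X)|^{-1/2}$ and
\[
\Big|F(x+y)(X)-\sum_{k<N}\frac1{k!}\partial_y^kF(x)(X)\Big|\leq C_N(\|y\|\|X\|)^Ne^{C\|y\|\|X\|}|D(X)|^{-1/2}.
\]
\item For $f\in C_c^\infty(i\fg^*)$ the function $x\mapsto F(x)(\check f)$ is smooth on $C_\Psi$ up to the boundary, and it may be differentiated under the integral sign.
\item For $f\in C_c^\infty(i\fg^*)$ and $y$ in a bounded set,
\[
t^{n-d}F(tx+y)(f_t)=\sum_{k<N}\frac{t^{-k}}{k!}\,\partial_y^kF(x)(\check f)+O(t^{-N}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The norm of $wX$ is controlled by the eigenvalues of $X$, hence by the norm of any conjugate of $X$. Since $|e^{x(wX)}|\leq1$ whenever $a_w\neq0$, part (i) follows from the Taylor expansion of $e^{y(wX)}$. The function $|D|^{-1/2}$ is locally integrable and homogeneous, so (ii) follows by dominated convergence. Finally $F(\nu)(X/t)=t^dF(\nu/t)(X)$, so the left side of (iii) equals
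\[
\int_\fg F(x+y/t)(X)\,a^0(X/\sqrt t)\,\check f(X)\,dX .
\]
Apply (i) with $y/t$ in place of $y$, noting that $\|X\|\leq C\sqrt t$ on the support. Removing the cutoff from the main terms costs $O(t^{-\infty})$.
\end{proof}

A \emph{limit character} $\gamma$ of $G$ consists of a $\theta$-stable Cartan subgroup, a positive system $\Psi$ of imaginary roots, and a character of the Cartan subgroup whose $\rho$-shifted differential $d\gamma\in\fh_\CC^*$ is weakly $\Psi$-dominant. The \emph{standard module} $I(\gamma)$ is parabolically induced from the corresponding limit of discrete series. It has infinitesimal character $d\gamma$.

\begin{theorem}\label{thm:standard}
\leavevmode
\begin{enumerate}[(i)]
\item $\Theta_{I(\gamma)}=F_{\fh,\Psi}(d\gamma)$ on a neighborhood of $0$ that does not depend on $\gamma$.
\item In the Grothendieck group, every irreducible admissible representation is an integer combination $\sum c_jI(\gamma_j)$ of standard modules with the same infinitesimal character. If its restriction to $[\fg,\fg]$ has infinitesimal character of norm at most $R$, one can achieve $\sum|c_j|\leq C(R)$.
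\item Every $\sigma\in\hat G$ is a composition factor of some $I(\gamma)$ with $\|\re d\gamma|_\fa\|\leq\|\rho\|$.
\item For every $\sigma\in\hat G$ there are $\lambda_h\in i\fs^*$, a parabolic subgroup $P$ with Levi factor $M=G_{\lambda_h}$, and $\sigma_M\in\hat M$ with infinitesimal character in $\lambda_h+i\ft^*+\fa^*$, such that $\sigma\cong\Ind_P^G\sigma_M$. Here $\ft\oplus\fa$ is any $\theta$-stable Cartan subalgebra of $\fm$.
\end{enumerate}
\end{theorem}

Part (i) is Rossmann's formula \cite{Ro78,Ro80}, continued analytically in $d\gamma|_\fa$. Parts (ii) and (iii) belong to the Langlands classification, see \cite[Section 6.6]{Vo81} and \cite[Chapter IV]{BoW}. Part (iv) is the reduction to real infinitesimal character \cite[Theorem 16.10]{Kn}. We recall the reason for the bound in (ii). The $c_j$ are entries of the inverse of a unitriangular multiplicity matrix of bounded size, so it suffices to bound the lengths of the standard modules. We may assume $G$ semisimple. Then every composition factor has a lowest $K$-type in a finite set depending only on $R$, and these $K$-types have bounded multiplicity in standard modules.

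Let $\fq=\fl_\CC\oplus\fu$ be a $\theta$-stable parabolic subalgebra with Levi subgroup $L$. We denote by $\cL_\fq$ cohomological induction in the middle degree, normalized as in \cite{KnV}. Call $\nu$ \emph{good} if $\re\langle\nu,\alpha\rangle>0$ for all $\alpha\in\Delta(\fu)$.

\begin{theorem}[{\cite[Theorems 1.2 and 1.3]{Vo84}, \cite[Chapters VIII and XI]{KnV}}]\label{thm:coh}
Let $\nu$ be good.
\begin{enumerate}[(i)]
\item On modules of finite length with infinitesimal character $\nu-\rho(\fu)$ the functor $\cL_\fq$ is exact. It takes an irreducible module $\tau$ to a nonzero irreducible module with infinitesimal character $\nu$, which is unitary if and only if $\tau$ is.
\item Fix a $\theta$-stable Cartan subgroup of $L$. Its limit characters $\gamma_L$ for $L$ with $d\gamma_L=\nu-\rho(\fu)$ correspond bijectively to its limit characters $\gamma$ for $G$ with $d\gamma=\nu$. The system $\Psi$ consists of $\Psi_L$ and the imaginary roots in $\fu$, and $\cL_\fq(I(\gamma_L))=I(\gamma)$ in the Grothendieck group.
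\end{enumerate}
\end{theorem}

Part (ii) is also written out in \cite[Section 10.2]{MR}. The last result we need describes the singularity of one irreducible character.

\begin{theorem}[{\cite{BV}, \cite{Ro95}, \cite[Theorem 1.4]{SV}}]\label{thm:cycle}
Let $\tau$ be an irreducible unitary representation of a real reductive group. At $0$, the character $\Theta_\tau$ has an asymptotic expansion in homogeneous distributions. The Fourier transform of the leading term is $\sum_Ob_O\beta_O$, a sum over nilpotent orbits of one dimension with nonnegative integers $b_O$, and
\[
\wf(\tau)=\bigcup_{b_O>0}\overline O .
\]
This set is $\{0\}$ if and only if $\tau$ is finite-dimensional.
\end{theorem}

We can now define the orbits precisely. Let $\lambda=\lambda_e+\lambda_h$ with commuting elements $\lambda_e\in i\fk^*$ and $\lambda_h\in i\fs^*$. Put $M=G_{\lambda_h}$ and $L=G_\lambda$, and let $P=MN$ be a parabolic subgroup with Levi factor $M$. Fix a $\theta$-stable Cartan subalgebra $\fh\subset\fl$. Let $\fq=\fl_\CC\oplus\fu\subset\fm_\CC$, where $\Delta(\fu)$ consists of the roots $\alpha$ of $\fm$ with $\langle\lambda_e,\alpha\rangle>0$.

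\begin{definition}\label{def:datum}
Let $R\geq1$. An \emph{$R$-datum} is a pair $(\lambda,\tau)$, where $\lambda$ is as above and $\tau\in\hat L$ has infinitesimal character $\lambda+y-\rho(\fu)$ for some $y\in\fh_\CC^*$ with
\begin{equation}\label{eq:datum}
\|y\|\leq R,\qquad \re\langle\lambda+y,\alpha\rangle\geq1/R\quad\text{for all }\alpha\in\Delta(\fu).
\end{equation}
We put
\[
\sigma(\lambda,\tau):=\Ind_P^G(\cL_\fq(\tau)),\qquad\cO(\lambda,\tau):=G\cdot(\lambda+\wf(\tau)).
\]
If $\sigma(\lambda,\tau)\cong\sigma$, we speak of an $R$-datum \emph{of} $\sigma$.
\end{definition}

\begin{proposition}\label{prop:exist}
If $R$ is large enough, every $\sigma\in\hat G$ has an $R$-datum.
\end{proposition}

Reductions of this kind are familiar, and a sharp one is proved in \cite{DMB}. We only need this crude form.

\begin{proof}
Take $\lambda_h$, $M$ and $\sigma_M$ from Theorem~\ref{thm:standard}(iv). By part (iii), $\sigma_M$ is a composition factor of a standard module $I(\gamma)$ of $M$ with
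\[
d\gamma=\lambda_h+\gamma_\ft+\gamma_\fa,\qquad\gamma_\ft\in i\ft^*,\quad\gamma_\fa\in\fa^*,\quad\|\gamma_\fa\|\leq R_0,
\]
where $R_0$ depends only on $G$. We look for $\lambda_e\in i\ft^*$ such that every root $\alpha$ of $\fm$ satisfies
\[
\langle\lambda_e,\alpha\rangle=0\qquad\text{or}\qquad|\langle\lambda_e,\alpha\rangle|\geq1+\|\alpha\|(\|\gamma_\ft-\lambda_e\|+R_0).
\]
Start with $\lambda_e=\gamma_\ft$. If some $\alpha$ violates the condition, project $\lambda_e$ to the subspace of $i\ft^*$ orthogonal to $\alpha$ and to all roots that are already orthogonal to $\lambda_e$. This moves $\lambda_e$ by at most $C|\langle\lambda_e,\alpha\rangle|$ and enlarges the set of roots orthogonal to it. So the process stops after a bounded number of steps, with $\|\gamma_\ft-\lambda_e\|$ bounded in terms of $G$.

Now $\lambda=\lambda_e+\lambda_h$ and $y=d\gamma-\lambda$ satisfy \eqref{eq:datum} for large $R$. By Theorem~\ref{thm:coh}, applied to $M$, we have $I(\gamma)=\cL_\fq(I(\gamma_L))$. Hence $\sigma_M=\cL_\fq(\tau)$ for a composition factor $\tau$ of $I(\gamma_L)$, and $\tau$ is unitary.
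\end{proof}

\begin{remark}
A tempered $\sigma\in\hat G$ is a standard module $I(\gamma)$ with $d\gamma\in i\fh^*$. We can then take $\lambda=d\gamma$ and $y=0$, since the numbers $\langle\lambda_e,\alpha\rangle$ lie in a fixed discrete set. For regular $\lambda$ we get $\cO_\sigma=G\cdot\lambda$. In general we get the support of $\widehat{F_{\fh,\Psi}(\lambda)}$, which is the closure of the union of orbits attached to $\sigma$ in \cite{Ro80}.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}

We will show that every nonempty countable family of $R$-data satisfies
\begin{equation}\label{eq:family}
\wf\Big(\bigoplus\sigma(\lambda,\tau)\Big)=\ac\Big(\bigcup\cO(\lambda,\tau)\Big).
\end{equation}
Any $S\subset\hat G$ has a countable dense subset whose orbits are dense in $\bigcup_{\sigma\in S}\cO_\sigma$. So \eqref{eq:family} and Lemma~\ref{lem:howe} give
\begin{equation}\label{eq:dense}
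\wf(\pi)=\ac\Big(\bigcup_{\sigma\in S}\cO_\sigma\Big)\qquad\text{whenever }\overline S=\supp\pi,
\end{equation}
which contains Theorem~\ref{thm:main}.

There are finitely many triples $(M,P,\fq)$ up to conjugation by $K$, and both sides of \eqref{eq:family} respect finite partitions of the family. We may therefore fix the triple. Put
\[
\pi_M=\bigoplus\cL_\fq(\tau),\qquad S_M=\bigcup M\cdot(\lambda+\wf(\tau))\subset i\fm^*.
\]
Since $G/P$ is compact, \cite[Theorem 2.3]{HW} says that $\wf(\Ind_P^G\pi_M)$ is the closure of the $G$-saturation of the preimage of $\wf(\pi_M)$ under $i\fg^*\to i\mathfrak p^*$. Under $i\fg^*\cong\fg$ this preimage is the $P$-invariant set $\wf(\pi_M)+\fn$. Thus
\[
\wf(\Ind_P^G\pi_M)=K\cdot(\wf(\pi_M)+\fn).
\]
On the other hand, $\langle\lambda,\alpha\rangle$ has nonzero imaginary part for every root $\alpha$ of $\fn$. Hence each $\zeta\in S_M$ acts invertibly on $\fn$, and $N\cdot\zeta=\zeta+\fn$. It follows that $\bigcup\cO(\lambda,\tau)=K\cdot(S_M+\fn)$. As $K$ is compact and $\fn\perp\fm$, the asymptotic cone of this set is $K\cdot(\ac(S_M)+\fn)$. So it suffices to prove \eqref{eq:family} for the group $M$.

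For the rest of this section we thus assume that $M=G$ and that $\fq$ is fixed. We write $\sigma=\cL_\fq(\tau)$ and $\cO_\sigma=\cO(\lambda,\tau)$ for the members of the family, and $\pi=\bigoplus\sigma$. Constants may depend on $G$ and $R$, but not on the datum. Let $\fz(\fl)$ be the center of $\fl$ and put
\begin{align*}
\fc&:=\{x\in i\fz(\fl)^*:\langle x,\alpha\rangle\in\RR\text{ for all roots }\alpha\},\\
\cC&:=\{x\in\fc:\langle x,\alpha\rangle>0\text{ for all }\alpha\in\Delta(\fu)\}.
\end{align*}
Then $\cC$ is an open convex cone in $\fc$. It contains every $\lambda$ of the family, and each of its points has stabilizer $L$.

Write $\tau$ as a combination of standard modules and apply $\cL_\fq$. By Theorems~\ref{thm:standard} and~\ref{thm:coh} we have, near $0$,
\begin{equation}\label{eq:chars}
e^{\rho(\fu)-\lambda}\,\Theta_\tau=\sum_jc_jF_j^L(y_j),\qquad
\Theta_\sigma=\sum_jc_jF_j(\lambda+y_j),\qquad\sum_j|c_j|\leq C.
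\end{equation}
Here $F_j^L$ is the family of Theorem~\ref{thm:orbitFT} for $L$ and a pair $(\fh_j,\Psi_j^L)$ from a fixed finite list. Likewise $F_j$ is the family for $G$ and $(\fh_j,\Psi_j)$, where $\Psi_j$ consists of $\Psi_j^L$ and the imaginary roots in $\fu$. Each $y_j$ is conjugate to $y$ under an inner automorphism of $\fl_\CC$, so $\|y_j\|\leq R$. Note that $\overline\cC\subset C_{\Psi_j}$. We introduce the Taylor coefficients
\[
u_k:=\frac1{k!}\sum_jc_j\,\partial_{y_j}^kF_j^L(0),\qquad
T_k(x):=\frac1{k!}\sum_jc_j\,\partial_{y_j}^kF_j(x)\quad(x\in\overline\cC).
\]
By Lemma~\ref{lem:taylor} they are tempered distributions on $\fl$ and $\fg$, with bounds independent of the datum. Both inclusions rest on the following description.

\begin{proposition}\label{prop:descent}
Let $b_O$ be the integers attached to $\tau$ by Theorem~\ref{thm:cycle}. There is $k_0\geq0$ such that for all $x\in\cC$:
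\begin{enumerate}[(i)]
\item $T_k(x)(\check f)=0$ for all $k$, if $f\in C_c^\infty(i\fg^*)$ has support disjoint from $G\cdot(x+\wf(\tau))$;
\item $T_k(x)=0$ for $k<k_0$, and $\widehat{T_{k_0}(x)}=\sum_Ob_O\,\beta_{G\cdot(x+O)}$.
\end{enumerate}
As the datum varies, $k_0$ and the $b_O$ take only finitely many values.
\end{proposition}

\begin{proof}
\textbf{Step 1: The group $L$.} Let $f\in C_c^\infty(i\fl^*)$ be supported close to a point outside $\wf(\tau)$. By Lemma~\ref{lem:trace}, \eqref{eq:diffop} and \eqref{eq:ft}, the value of $e^{\rho(\fu)-\lambda}\Theta_\tau$ on $f_t$ is $O(t^{-\infty})$. Lemma~\ref{lem:taylor}(iii) with $x=0$ then gives $\widehat{u_k}(f)=0$ for all $k$. Therefore
\begin{equation}\label{eq:suppu}
\supp\widehat{u_k}\subset\wf(\tau).
\end{equation}
The function $u_k$ is homogeneous of degree $k-d_L$, where $2d_L$ is the number of roots of $\fl$. So the first nonzero one, $u_{k_0}$, is the leading term of $\Theta_\tau$, and $\widehat{u_{k_0}}=\sum b_O\beta_O$. Comparing degrees gives $k_0=d_L-\frac12\dim O$ whenever $b_O>0$. Testing against a Gaussian and using Lemma~\ref{lem:taylor}(i) bounds the $b_O$. They are integers, which proves the last assertion.

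\textbf{Step 2: Descent.} Fix $x\in\cC$ and regard elements of $i\fg^*$ as matrices. Choose $\delta>0$ such that distinct eigenvalues of $x$ are more than $8\delta$ apart. Let $Y\in i\fl^*$ have spectral radius at most $2\delta$. Since $Y$ commutes with $x$, the map $\ad(x+Y)$ is invertible on $\fg/\fl$, and
\[
x=\sum_z\frac z{2\pi i}\oint_{|w-z|=3\delta}(w-x-Y)^{-1}\,dw,
\]
where $z$ runs over the eigenvalues of $x$. This formula is compatible with conjugation, so $G_{x+Y}=L_Y$. Moreover, the contours stay at distance at least $\delta$ from the spectrum. Hence $g\cdot x$ is bounded when $g\cdot(x+Y)$ is bounded, uniformly in $Y$. As $G\cdot x$ is closed, $gL$ then stays in a compact subset of $G/L$.

The orbit $G\cdot(x+Y)$ fibers over $G/L$ with fiber $L\cdot Y$. Its tangent space is the sum of $\fl/\fl_Y$ and the orthogonal complement of $\fl$ in $\fg$, and the two summands are orthogonal for the symplectic form. On the first we get the form of $L\cdot Y$. On the second the Pfaffian is, up to sign, a fixed multiple of $J(x+Y):=|\det\ad(x+Y)|_{\fg/\fl}|^{1/2}$. Thus, for an invariant measure on $G/L$ independent of $x$ and $Y$,
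\begin{equation}\label{eq:liouville}
\beta_{G\cdot(x+Y)}(f)=J(x+Y)\int_{G/L}\int_{L\cdot Y}f(g\cdot(x+Y'))\,d\beta_{L\cdot Y}(Y')\,dg .
\end{equation}

Choose $\omega\in C^\infty(G)$ with support proper over $G/L$ and with $\int_L\omega(gl)\,dl=1$ for all $g$. Choose also a smooth function $\kappa(Y)$ of the characteristic polynomial of $Y$ which equals one for spectral radius at most $\delta$ and is supported where the spectral radius is less than $2\delta$. For $f\in C_c^\infty(i\fg^*)$ put
\[
\Phi(Y):=\kappa(Y)\,J(x+Y)\int_G\omega(g)f(g\cdot(x+Y))\,dg .
\]
By the compactness statement above, only $g$ in a fixed compact set contribute. Hence $\Phi\in C_c^\infty(i\fl^*)$, and $G\cdot(x+Y)$ meets $\supp f$ for every $Y\in\supp\Phi$. With compatible Haar measures, \eqref{eq:liouville} becomes
\begin{equation}\label{eq:transfer}
\beta_{G\cdot(x+Y)}(f)=\beta_{L\cdot Y}(\Phi)\qquad\text{if $Y$ has spectral radius at most }\delta .
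\end{equation}

\textbf{Step 3: Comparison of Taylor coefficients.} If $Y\in C_{\Psi_j^L}$ is small and regular for $L$, then $x+Y\in C_{\Psi_j}$ is regular for $G$. So \eqref{eq:transfer} reads $F_j(x+Y)(\check f)=F_j^L(Y)(\check\Phi)$. By Lemma~\ref{lem:taylor}(ii) both sides have the same derivatives at $Y=0$. The $k$-th derivatives are polynomial in the direction, so they also agree in the complex direction $y_j$. Summing over $j$ gives
\[
T_k(x)(\check f)=\widehat{u_k}(\Phi).
\]
Now (i) follows from \eqref{eq:suppu}. Part (ii) follows from Step 1 and \eqref{eq:transfer} for nilpotent $Y$.
\end{proof}

\subsection{Proof of the Inclusion \texorpdfstring{$\ac(\osupp\pi)\subset\wf(\pi)$}{AC in WF}}

We first show that decay of the characters survives a shift of their parameter. For $\mu\in\cC$ put
\[
\Theta_\sigma^\mu:=\sum_jc_jF_j(\lambda+\mu+y_j).
\]
No integrality is required of $\mu$, so this need not be a character.

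\begin{proposition}\label{prop:shift}
Fix $\mu\in\cC$ and $C_0>0$. If $\sup_\sigma|\Theta_\sigma(a_{t,\eta})|$ is negligible on $U$, then so is the supremum of $|\Theta_\sigma^\mu(a_{t,\eta})|$ over all data of the family with $\|\lambda\|\leq C_0t$.
\end{proposition}

\begin{proof}
Let $W$ be the Weyl group of $(\fg_\CC,\fh_\CC)$ and put $\nu=\lambda+y$. By Chevalley's restriction theorem there is an invariant entire function $E_\mu$ on $\fg_\CC$ which restricts to $\sum_{\mu'\in W\mu}e^{\mu'}$ on $\fh_\CC$. Identify each $\fh_{j,\CC}$ with $\fh_\CC$ by an inner automorphism of $\fl_\CC$ taking $y_j$ to $y$. It fixes $\lambda$ and $\mu$. Theorem~\ref{thm:orbitFT}(ii) shows that
\[
E_\mu\,F_j(\nu)=\sum_{\mu'\in W\mu}F_j(\nu+\mu').
\]
By \eqref{eq:box} we can isolate the term $\mu'=\mu$:
\begin{equation}\label{eq:shift}
\prod_{\mu'\neq\mu}\big(\Box-\langle\nu+\mu',\nu+\mu'\rangle\big)\,(E_\mu\Theta_\sigma)
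=\Big(\prod_{\mu'\neq\mu}2\langle\nu,\mu-\mu'\rangle\Big)\,\Theta_\sigma^\mu .
\end{equation}

We claim that the scalar on the right is bounded away from zero. Choose a positive system containing $\Delta(\fu)$ on which $\re\langle\nu,\cdot\rangle\geq0$. Then $\mu$ is dominant, so $\mu-\mu'$ is a nonnegative combination of simple roots. For $\mu'\neq\mu$ we have
\[
2\langle\mu,\mu-\mu'\rangle=\langle\mu-\mu',\mu-\mu'\rangle>0 .
\]
Since $\mu$ is orthogonal to the roots of $\fl$, some simple root in $\Delta(\fu)$ has a positive coefficient. There are finitely many positive systems, so \eqref{eq:datum} gives $\re\langle\nu,\mu-\mu'\rangle\geq c(\mu)/R$ with $c(\mu)>0$. This proves the claim.

The differential operator in \eqref{eq:shift} has fixed order, and its coefficients are bounded by a power of $t$. Transpose it onto $a_{t,\eta}$, multiply by $E_\mu$, and use \eqref{eq:diffop}.
\end{proof}

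Next we show that Liouville measure cannot disappear to infinite order at a limit point of orbits.

\begin{proposition}\label{prop:notflat}
Let $O\subset i\fl^*$ be a nilpotent $L$-orbit, $x_\infty\in\overline\cC$, $\xi\in i\fg^*$ and $\varepsilon>0$. Assume that $G\cdot(x+O)$ meets the open ball $B_\varepsilon(\xi)$ for points $x\in\cC$ arbitrarily close to $x_\infty$. Let $f\in C_c^\infty(i\fg^*)$ be nonnegative with $f\geq1$ on $B_{2\varepsilon}(\xi)$. Then there is $A>0$ such that for every small $s>0$ some $x(s)\in\cC$ satisfies
\[
\|x(s)-x_\infty\|<s,\qquad\beta_{G\cdot(x(s)+O)}(f)\geq s^A .
\]
\end{proposition}

\begin{proof}
Fix $e\in O$. The sets
\[
\{(x,g)\in\cC\times G:\ \|x-x_\infty\|<s,\ \|g\cdot(x+e)-\xi\|<\varepsilon\},\qquad s>0,
\]
are nonempty and form a semialgebraic family. Such a family has a semialgebraic section $s\mapsto(x(s),g(s))$, see \cite[Chapter 6]{vdD}. A positive semialgebraic function of $s$ is bounded above and below by powers of $s$ as $s\to0$, see \cite[Section 2.6]{BCR}. So there is $B>0$ such that for small $s$
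\[
\|\Ad^*(g(s))\|\leq s^{-B},\qquad J(x(s))\geq s^B .
\]
Since $J(x+e)=J(x)$, formula \eqref{eq:liouville} can be written as
\[
\beta_{G\cdot(x+O)}(f)=J(x)\int_{G/L_e}f(g\cdot(x+e))\,dg
\]
with an invariant measure that does not depend on $x$. Let $V_s\subset G$ be the exponential of the ball of radius $s^{B+1}$. For $v\in V_s$ the point $g(s)v\cdot(x(s)+e)$ lies within $Cs$ of $g(s)\cdot(x(s)+e)$, hence in $B_{2\varepsilon}(\xi)$ for small $s$. The image of $g(s)V_s$ in $G/L_e$ has the same measure as that of $V_s$, which is at least $c\,s^{n(B+1)}$. So any $A>B+n(B+1)$ will do.
\end{proof}

\begin{theorem}\label{thm:lower}
We have $\ac(\bigcup_\sigma\cO_\sigma)\subset\wf(\pi)$.
\end{theorem}

\begin{proof}
Suppose that $\xi$ lies in the asymptotic cone but not in $\wf(\pi)$. By Lemma~\ref{lem:trace}, $\sup_\sigma|\Theta_\sigma(a_{t,\eta})|$ is negligible on some ball $U=B_{3\varepsilon}(\xi)$. Fix a nonnegative $f\in C_c^\infty(U)$ with $f\geq1$ on $B_{2\varepsilon}(\xi)$.

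Choose data $(\lambda_r,\tau_r)$ in the family, points $\xi_r\in\cO_{\sigma_r}$ and numbers $t_r\to\infty$ with $\xi_r/t_r\to\xi$. The point $x_r:=\lambda_r/t_r\in\cC$ has the same eigenvalues as $\xi_r/t_r$, so it stays bounded. After passing to a subsequence we may assume the following:
\begin{itemize}
\item $x_r\to x_\infty\in\overline\cC$;
\item the numbers $k_0$ and $b_O$ of Proposition~\ref{prop:descent} do not depend on $r$;
\item $\xi_r\in G\cdot(\lambda_r+\overline{O_1})$ for a fixed orbit $O_1$ with $b_{O_1}\geq1$.
\end{itemize}
Nilpotent orbits are cones, so $G\cdot(x_r+O_1)$ meets $B_\varepsilon(\xi)$ for large $r$.

Let $T_{r,k}$ be the Taylor coefficients of the $r$-th datum. By Proposition~\ref{prop:descent}(ii), the function
\[
h(x):=T_{r,k_0}(x)(\check f)=\sum_Ob_O\,\beta_{G\cdot(x+O)}(f),\qquad x\in\cC,
\]
does not depend on $r$. By Lemma~\ref{lem:taylor}(ii) it extends smoothly to $\overline\cC$. We claim that all its derivatives vanish at $x_\infty$.

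Fix $p\geq0$ and $\mu\in\cC$. Proposition~\ref{prop:shift} and \eqref{eq:ft} give $\Theta_{\sigma_r}^\mu(f_{t_r})=O(t_r^{-\infty})$. Expand the left side by Lemma~\ref{lem:taylor}(iii), with $x=x_r$, directions $\mu+y_j$ and $N=k_0+p+1$. For $k<k_0$ the coefficient $T_{r,k}$ vanishes on all of $\cC$, and so do its derivatives along $\fc$. We obtain
\[
\sum_{m=0}^{p}\ \sum_{k=k_0}^{k_0+p-m}\frac{t_r^{-m-k}}{m!}\,\partial_\mu^mT_{r,k}(x_r)(\check f)=O\big(t_r^{-k_0-p-1}\big).
\]
The left side is a polynomial in $\mu\in\fc$ of degree at most $p$. Its coefficients are fixed linear combinations of its values at finitely many points of the open set $\cC$, so they obey the same bound. Its homogeneous part of degree $p$ is $t_r^{-k_0-p}\,\partial_\mu^ph(x_r)/p!$. Hence $\partial_\mu^ph(x_r)=O(1/t_r)$, and $\partial_\mu^ph(x_\infty)=0$ for all $\mu\in\fc$. This proves the claim.

As $\overline\cC$ is convex, Taylor's formula gives $h(x)=O(\|x-x_\infty\|^N)$ near $x_\infty$ for every $N$. But $h(x)\geq\beta_{G\cdot(x+O_1)}(f)$, which contradicts Proposition~\ref{prop:notflat}.
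\end{proof}

\subsection{Proof of the Inclusion \texorpdfstring{$\wf(\pi)\subset\ac(\osupp\pi)$}{WF in AC}}

Here we need that $\Theta_\sigma$ decays away from $\cO_\sigma$, uniformly in $\sigma$.

\begin{proposition}\label{prop:decay}
Let $\varepsilon>0$. Then $\Theta_\sigma(a_{t,\eta})=O(t^{-\infty})$, uniformly for $a$ in a bounded subset of $C_c^\infty(\fg)$ and for all $\sigma$ and $\eta$ with $\cO_\sigma\cap B_{\varepsilon t}(t\eta)=\emptyset$.
\end{proposition}

\begin{proof}
By \eqref{eq:chars} and Lemma~\ref{lem:taylor}(i) we have, on a fixed neighborhood of $0$,
\[
\Big|\Theta_\sigma(X)-\sum_{k<N}T_k(\lambda)(X)\Big|\leq C_N\|X\|^N|D(X)|^{-1/2}.
\]
By homogeneity, the integral of the right side against $|a(\sqrt t\,X)|$ is $O(t^{-(N+n-d)/2})$. Since $N$ is arbitrary, it remains to estimate $T_k(\lambda)(a_{t,\eta})$ for fixed $k$.

Write $a=\check f$ and choose $\kappa\in C_c^\infty(B_\varepsilon(0))$ equal to one near $0$. Split $a=a'+a''$, where $a'=\check f_1$ and $f_1(\zeta)=\kappa(\zeta/\sqrt t)f(\zeta)$. Then $a'_{t,\eta}=\check f_2$ for some $f_2\in C_c^\infty(B_{\varepsilon t}(t\eta))$. So $T_k(\lambda)(a'_{t,\eta})=0$ by Proposition~\ref{prop:descent}(i). Every Schwartz seminorm of $a''$ is $O(t^{-\infty})$. By Lemma~\ref{lem:taylor}(i),
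\[
|T_k(\lambda)(a''_{t,\eta})|\leq C_k\int_\fg\|X\|^k|D(X)|^{-1/2}\,|a''(\sqrt t\,X)|\,dX=O(t^{-\infty}).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:upper}
We have $\wf(\pi)\subset\ac(\bigcup_\sigma\cO_\sigma)$.
\end{theorem}

\begin{proof}
Let $\xi$ lie outside the asymptotic cone. Then $\xi\neq0$, and there is $\varepsilon>0$ such that for all large $t$ the ball $B_{2\varepsilon t}(t\xi)$ meets no $\cO_\sigma$. By Proposition~\ref{prop:decay}, $\sup_\sigma|\Theta_\sigma(a_{t,\eta})|$ is negligible on $B_\varepsilon(\xi)$. Lemma~\ref{lem:trace} gives $\xi\notin\wf(\pi)$.
\end{proof}

Theorems~\ref{thm:lower} and~\ref{thm:upper} prove \eqref{eq:family}, and with it Theorem~\ref{thm:main}.

\section{Example: Discrete spectrum at singular elliptic points}

We first deduce the criterion for discrete spectrum and then apply it to vector bundles over homogeneous spaces of the symplectic group.

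\begin{proof}[Proof of Theorem~\ref{thm:discrete}]
After conjugation we may assume $\xi\in i\fk^*$. Let $\mathcal A\subset\hat G$ consist of those $\sigma$ whose chosen datum $(\lambda,\tau)$ has $\lambda_h=0$, a stabilizer $G_\lambda$ with compact center, and $\dim\tau<\infty$. This set is countable. Put $S=\supp\pi\setminus\mathcal A$. We claim that
\begin{equation}\label{eq:claim}
\xi\notin\ac\Big(\bigcup_{\sigma\in S}\cO_\sigma\Big).
\end{equation}

Otherwise there are $\sigma_r\in S$ with data $(\lambda_r,\tau_r)$, numbers $t_r\to\infty$, and points of $t_r^{-1}\cO_{\sigma_r}$ converging to $\xi$. The map $G\times i\fl^*\to i\fg^*$, $(g,Y)\mapsto g\cdot(\xi+Y)$, is a submersion at $(1,0)$. So we may take these points in the form $\xi+Y_r$ with $Y_r\in i\fl^*$ and $Y_r\to0$. Choose $g_r\in G$ with
\[
\xi+Y_r\in g_r\cdot(\lambda_r/t_r+\wf(\tau_r)).
\]
Then $g_r\cdot\lambda_r/t_r=\xi+Y_r^s$, where $Y_r^s$ is the semisimple part of $Y_r$. For large $r$ the stabilizer of this point lies in $L$, so $W_r:=g_r\cdot\wf(\tau_r)$ is a cone of nilpotent elements of $i\fl^*$ commuting with $Y_r^s$. Let $L^\circ$ be the identity component of $L$ and put
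\[
Z_r:=L^\circ\cdot(Y_r^s+W_r).
\]
This set is connected, contains $Y_r$, and satisfies $\xi+Z_r\subset t_r^{-1}\cO_{\sigma_r}$. All its elements have the same eigenvalues as $Y_r$.

If infinitely many $Z_r$ were unbounded, they would contain points of norm one. A limit $e$ of such points is nonzero and nilpotent, and $\xi+e\in\wf(\pi)$ by Theorem~\ref{thm:main}. This is excluded by assumption. So $Z_r$ is bounded for large $r$. Then $W_r=\{0\}$, and $\tau_r$ is finite-dimensional. Moreover $Y_r$ has a bounded $L^\circ$-orbit, so it has no component in a noncompact simple ideal of $\fl$. Since $L$ has compact center, $\xi+Y_r$ is elliptic and its stabilizer has compact center. Thus $\sigma_r\in\mathcal A$, and this contradiction proves \eqref{eq:claim}.

Split the direct integral decomposition as $\pi=\pi_1\oplus\pi_2$, with $\pi_1$ carried by $\mathcal A$ and $\pi_2$ by $S$. Since $\supp\pi_2\subset\overline S$, formulas \eqref{eq:dense} and \eqref{eq:claim} show that $\xi\notin\wf(\pi_2)$. Hence $\xi\in\wf(\pi_1)$. As $\mathcal A$ is countable, $\pi_1$ is a Hilbert direct sum of elements of $\mathcal A$. The asymptotic cone of finitely many orbits consists of nilpotent elements. Since $\xi$ is not nilpotent, Theorem~\ref{thm:main} shows that infinitely many inequivalent summands occur.
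\end{proof}

The condition on the center cannot be dropped. If $\sigma_{k,s}$, with $k\in\mathbb Z$ and $s\in\RR$, is the unitary principal series of $\mathrm{SL}(2,\CC)$, then $\bigoplus_k\int_{[0,1]}^\oplus\sigma_{k,s}\,ds$ has regular elliptic elements in its wave front set and no irreducible subrepresentation.

\begin{proposition}
Let $p/2<q<p$. Let $H\subset G=\Sp(2p,\RR)$ be a closed subgroup whose identity component is the standard $\Sp(2q,\RR)$, for instance $\Sp(2q,\RR)\times\Sp(2p-2q,\mathbb Z)$. For every nonzero finite-dimensional unitary representation $\chi$ of $H$, the representation $\Ind_H^G\chi$ has infinitely many inequivalent irreducible subrepresentations.
\end{proposition}

For trivial $\chi$ this follows from \cite[Theorem 1.7]{HO}. The wave front set below contains no regular semisimple element, so the spectral results of \cite{HW} give no information in this range.

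\begin{proof}
Since $\fh$ is semisimple and $\dim\chi<\infty$, \cite[Theorem 2.2]{HW} gives $\wf(\Ind_H^G\chi)=\overline{G\cdot i(\fg/\fh)^*}$. Identify $i\fg^*$ with the quadratic forms on $\RR^{2p}$. Then $G\cdot i(\fg/\fh)^*$ consists of the forms that vanish on some symplectic subspace of dimension $2q$. With $c=p-q$, every element of the wave front set therefore has rank at most $4c<2p$.

In symplectic coordinates $(u_j,v_j)$ consider
\[
\xi=\sum_{j=1}^c\Big(a_j(u_j^2+v_j^2)-b_j(u_{c+j}^2+v_{c+j}^2)\Big),
\]
where the $2c$ numbers $a_j,b_j$ are positive and distinct. This form vanishes on the subspace defined by $(u_{c+j},v_{c+j})=\sqrt{a_j/b_j}\,(u_j,v_j)$ for $1\leq j\leq c$, which is symplectic of dimension $2q$. So $\xi$ is an elliptic element of the wave front set, of rank $4c$. Its stabilizer $L=\mathrm U(1)^{2c}\times\Sp(2p-4c,\RR)$ has compact center. A nonzero nilpotent $e\in i\fl^*$ is a form in the remaining coordinates, so $\xi+e$ has rank greater than $4c$ and lies outside the wave front set. Theorem~\ref{thm:discrete} applies.
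\end{proof}

\end{document}
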